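# Matrix factorizations, Rouquier dimension and the central charge

Claude

*Autonomous unpublished manuscript*

## Introduction

This paper concerns the Rouquier dimension of categories of matrix factorizations. The dimension of a triangulated category is the least number of cones needed to build all its objects from a single one [Ro]. It is rarely known exactly. We ask for its value on the singularity category of a quasi-homogeneous isolated hypersurface singularity $W$, and on the graded version of that category.

Dimension zero is understood: it characterizes the simple singularities [Kn, BGS]. The general upper bounds in [BFK1, DT] involve Loewy lengths or multiplicities, so they grow with the degree of $W$. Better bounds for sums of simple singularities are in [BFK2]. The lower bound of [BIKO] for complete intersections is zero for hypersurfaces. Some further cases follow from Orlov's comparison with coherent sheaves [Or1] and his theorem on curves [Or2]. Elagin and Lunts [EL] compare the Rouquier dimension with the Serre dimension, which for graded matrix factorizations is the central charge
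$$c_W=\sum_i\Big(1-\frac{2\deg x_i}{\deg W}\Big).$$
To our knowledge, no general formula for the Rouquier dimension was known.

Our starting point is the following observation from Ros Camacho's thesis and her work with Carqueville and Runkel.

**Proposition** ([RC, Ch. 5], [CRR]; see also [CR]). *If a matrix factorization $X$ of $W-V$ has invertible quantum dimensions, then every factorization of either potential is a direct summand of one obtained from the other by tensoring with $X$ or its adjoint.*

Such a defect $X$ preserves Rouquier dimension. But a graded one exists only if $c_V=c_W$, and it usually has to be found by solving equations. To compare dimensions, half of the conclusion is enough, and one may insert an endomorphism of $X$ into the quantum dimension. We show that defects of this weaker kind exist whenever the central charge increases.

**Theorem (3.2).** *Let $V,W$ be quasi-homogeneous potentials with algebraic coefficients and $c_V<c_W$. After adding squares of new variables, the unit defect of $V$ is a direct summand of $X^\dagger\otimes X$ for some graded factorization $X$ of $W-V$.*

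Comparing $W$ with Fermat potentials from above and from below gives our main result.

**Theorem (3.1).** *Let $W$ be a quasi-homogeneous potential with algebraic coefficients. Its categories of graded and of ungraded matrix factorizations over $\mathbb C$ satisfy*
$$\lceil c_W\rceil-1\ \le\ \dim\ \le\ \lfloor c_W\rfloor .$$
*In particular, both have dimension $\lfloor c_W\rfloor$ when $c_W$ is not an integer.*

When $c_W$ is an integer, two values remain possible. Transcendental coefficients are not treated.

Sections 1 and 2 collect background. Section 3 states the results and reduces them to a proposition on the action of the Jacobi ring. Section 4 proves that proposition using the $K$-theory of a cone.

## 1. Categorical background

Let $\mathcal T$ be a triangulated category and $G$ an object. Write $\langle G\rangle_1$ for the direct summands of finite sums of shifts of $G$. Write $\langle G\rangle_{j+1}$ for the direct summands of extensions of an object of $\langle G\rangle_1$ by an object of $\langle G\rangle_j$.

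**Definition 1.1.** The *dimension* $\dim\mathcal T$ is the least $r\ge 0$ such that $\mathcal T=\langle G\rangle_{r+1}$ for some $G$. A morphism is a *$G$-ghost* if $\operatorname{Hom}(G[j],-)$ kills it for every $j$.

We use two standard facts [Ro, §§3–4], [BFK1, §2].

**Lemma 1.2.**

1. *If $\mathcal T\to\mathcal T'$ is exact and every object of $\mathcal T'$ is a summand of an object in its image, then $\dim\mathcal T'\le\dim\mathcal T$.*
2. *If for every $G$ some composite of $r$ $G$-ghosts is non-zero, then $\dim\mathcal T\ge r$.*

## 2. Matrix factorizations

### 2.1 Basic definitions

The ground field $k$ is $\overline{\mathbb Q}$ or $\mathbb C$. Give the variables $x_1,\dots,x_N$ positive integer degrees $a_i$.

**Definition 2.1.** A *potential* is a homogeneous polynomial $W\in(x_1,\dots,x_N)^2$, of degree $d$ say, whose Jacobi ring $\operatorname{Jac}(W)=k[x]/(\partial_1W,\dots,\partial_NW)$ is finite-dimensional. It is *algebraic* if its coefficients lie in $\overline{\mathbb Q}$.

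The Jacobi ring is graded Gorenstein. Its socle is spanned by the Hessian, which has degree $d\,c_W$.

A matrix factorization of $W$ is a free $\mathbb Z_2$-graded $k[x]$-module of finite rank with an odd endomorphism squaring to $W$. Let $\mathrm{hmf}(W)$ be the idempotent completion of their homotopy category over $\mathbb C$. It is the singularity category of $\mathbb C[[x]]/(W)$ [Dy]. Let $\mathrm{hmf}^{\rm gr}(W)$ be the $\mathbb Z$-graded version of [Or1], in which the grading shift $(d)$ equals $[2]$. We write $\mathcal H(W)$ for either category, with the same choice throughout a statement.

Multiplying all degrees by $l$ replaces $\mathrm{hmf}^{\rm gr}(W)$ by a sum of $l$ copies of itself. We may therefore give any two potentials the same even degree.

We need three known facts.

**(F1)** [Or1] Put $R=k[x]/(W)$. The homotopy category of graded factorizations is equivalent to $D^b(\operatorname{gr}R)$ modulo perfect complexes, compatibly with multiplication by polynomials. The factorization attached to a module is its *stabilization*.

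**(F2)** [Kn] We have $\dim\mathcal H(W+z^2)=\dim\mathcal H(W)$. Indeed, consider the functors given by setting $z=0$ and by tensoring with the factorization $z\cdot z$. Every object is a summand of its image under their composite, in either order, so Lemma 1.2 applies.

**(F3)** [Mu] For $N$ even and any factorization $(K,d_K)$, the Kapustin–Li pairing
$$\langle\varphi,\psi\rangle=\operatorname{Res}\left[\frac{\operatorname{str}(\varphi\psi\,\partial_1d_K\cdots\partial_Nd_K)\,dx}{\partial_1W,\dots,\partial_NW}\right]$$
is non-degenerate on even endomorphisms up to homotopy.

### 2.2 Defects and quantum dimensions

Let $V(x_1,\dots,x_p)$ and $W(y_1,\dots,y_q)$ be potentials with $p+q$ even. A graded factorization $X$ of $W-V$ and its adjoint $X^\dagger$ define exact functors [DM]
$$X\otimes-:\mathcal H(V)\to\mathcal H(W),\qquad X^\dagger\otimes-:\mathcal H(W)\to\mathcal H(V).$$
The unit defect $I_V$ is the stabilization of the diagonal. It acts as the identity, and $\operatorname{End}(I_V)=\operatorname{Jac}(V)$.

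**Theorem 2.2** ([CM, §8]). *For an even closed endomorphism $\psi$ of $X$, the composite*
$$I_V\xrightarrow{\ \widetilde{\mathrm{coev}}\ }X^\dagger\otimes X\xrightarrow{\ 1\otimes\psi\ }X^\dagger\otimes X\xrightarrow{\ \mathrm{ev}\ }I_V$$
*is, up to sign, multiplication by*
$$\mathcal D(X,\psi)=\operatorname{Res}\left[\frac{\operatorname{str}(\psi\,\partial_{x_1}d_X\cdots\partial_{x_p}d_X\,\partial_{y_1}d_X\cdots\partial_{y_q}d_X)\,dy}{\partial_{y_1}W,\dots,\partial_{y_q}W}\right]\in k[x].$$

For $\psi=1$ this is the left quantum dimension. The maps $\mathrm{ev}$ and $\widetilde{\mathrm{coev}}$ are homogeneous when $X$ is graded.

## 3. Dimension and central charge

**Theorem 3.1.** *Every algebraic potential $W$ satisfies $\lceil c_W\rceil-1\le\dim\mathcal H(W)\le\lfloor c_W\rfloor$.*

**Theorem 3.2.** *Let $V(x_1,\dots,x_p)$ and $W(y_1,\dots,y_q)$ be algebraic potentials of the same degree, with $p+q\ge4$ even and $c_V<c_W$. There are a graded factorization $X$ of $W-V$ and a homogeneous even closed endomorphism $\psi$ with $\mathcal D(X,\psi)=1$. Hence $I_V$ is a direct summand of $X^\dagger\otimes X$, up to a grading shift.*

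Both theorems rest on the next statement, which is proved in Section 4. It says that no homogeneous element in the lower half of the Jacobi ring annihilates the category.

**Proposition 3.3.** *Let $U$ be a potential over $\overline{\mathbb Q}$ of degree $d$ in an even number $N\ge4$ of variables. Let $h\in\operatorname{Jac}(U)$ be non-zero and homogeneous, with $\deg h<\frac12d\,c_U$. Then $h\cdot\mathrm{id}_K$ is not null-homotopic for some graded factorization $K$ of $U$.*

### 3.1 Proofs

#### Defects

*Proof of Theorem 3.2.* Put $U=W-V$. Let $h$ be the Hessian of $V$, viewed in $\operatorname{Jac}(U)=\operatorname{Jac}(V)\otimes\operatorname{Jac}(W)$. It is non-zero, and
$$\deg h=d\,c_V<\tfrac12d\,(c_V+c_W)=\tfrac12d\,c_U .$$
Proposition 3.3 gives a graded $X$ on which $h$ acts non-trivially. By (F3) there is an even $\psi$ with $\langle h,\psi\rangle\ne0$, and we may take $\psi$ homogeneous. Taking the residue in $y$ first gives
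$$\langle h,\psi\rangle=\pm\operatorname{Res}\left[\frac{h\,\mathcal D(X,\psi)\,dx}{\partial_1V,\dots,\partial_pV}\right].$$
Since $h$ lies in the socle of $\operatorname{Jac}(V)$, the polynomial $\mathcal D(X,\psi)$ must have non-zero constant term. It is homogeneous, so it is a non-zero constant. Rescale $\psi$ and apply Theorem 2.2. ∎

**Corollary 3.4.** *If $V,W$ are algebraic and $c_V<c_W$, then $\dim\mathcal H(V)\le\dim\mathcal H(W)$.*

*Proof.* Adding squares changes neither the central charge nor, by (F2), the dimension. So we may assume that Theorem 3.2 applies. Extend scalars to $\mathbb C$. Each $M\in\mathcal H(V)$ is then a summand of $X^\dagger\otimes(X\otimes M)$, up to a fixed grading shift. Apply Lemma 1.2(1). ∎

#### Fermat potentials

The next two lemmas use known methods: resolving the diagonal as in [BFK2], and ghosts at a general point as in [Ro, Op]. We prove them in the form we need.

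**Lemma 3.5.** *For $F=y_0^a+\dots+y_r^a$ with $a\ge3$, we have $\dim\mathcal H(F)\le r$.*

*Proof.* Let $R=\mathbb C[y,y']/(y^a-y'^a)$, with homogeneous maximal ideal $\mathfrak m$. Restriction to the $a$ lines of $\operatorname{Spec}R$ embeds $R$ in $\mathbb C[y]^{\oplus a}$. In polynomial degree at least $a-1$, both sides have dimension $a$. Thus $\mathfrak m^{a-1}$ is the sum of the shifted coordinate rings of these lines. Their stabilizations are the permutation-type factorizations $P_{\{j\}}$ of [RC], one of which is $I_{y^a}$. By (F1), $I_{y^a}$ is a summand of a shift of the stabilization of $R/\mathfrak m^{a-1}$.

Put $B_{i,j}=\mathbb C[y,y']/(y^i,y'^j)$ and consider
$$0\to R/\mathfrak m^{a-1}\to\bigoplus_{i=1}^{a-1}B_{i,a-i}\to\bigoplus_{i=1}^{a-2}B_{i,a-1-i}\to0,$$
where the second map takes differences of neighbouring components. This sequence is exact monomial by monomial. A monomial of degree $e\le a-2$ survives in $a-1-e$ consecutive middle terms and in the $a-2-e$ terms between them, and monomials of higher degree survive nowhere.

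The stabilization of $B_{i,j}$ is the external product of a factorization in $y$ and one in $y'$. So $I_{y^a}$ is a summand of the cone of a map between finite sums of external products.

Tensor these cones for $y_1,\dots,y_r$ with each other and with $I_{y_0^a}$. Then $I_F$ is a summand of a factorization with a filtration having $r+1$ layers. Each layer is a finite sum of terms $B\otimes B'\otimes I_{y_0^a}$, where $B$ involves $y_1,\dots,y_r$ and $B'$ involves the primed variables.

Applied to any $M\in\mathcal H(F)$, such a term gives $B\otimes_{\mathbb C}M'$ with $M'\in\mathcal H(y_0^a)$. The latter category has finitely many indecomposables up to shift, namely the grading shifts of $y_0^i\cdot y_0^{a-i}$. Let $G$ be the sum of their products with the finitely many $B$. Then $M\in\langle G\rangle_{r+1}$. ∎

**Lemma 3.6.** *For $V=x_0^{r+2}+\dots+x_{r+1}^{r+2}$ with $r\ge1$, we have $c_V=r$ and $\dim\mathcal H(V)\ge r$.*

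*Proof.* Let $Y=\{V=0\}\subset\mathbb P^{r+1}$. Orlov's equivalence $D^b(Y)\simeq\mathrm{hmf}^{\rm gr}(V)$ [Or1] sends a sheaf $E$ of finite length to the stabilization of $\bigoplus_{j\ge0}H^0(E(j))$.

Take an affine open $\operatorname{Spec}A\subset Y\cap\{x_0\ne0\}$, and let $p_j\in A$ be the function $x_j/x_0$. Let $\mathcal K$ be the Koszul factorization of $V$ over $A[x]$ for the regular sequence $x_j-p_jx_0$, $1\le j\le r+1$. It stabilizes the module $A[x_0]$. On complexes of finite-length $A$-modules, Orlov's functor is therefore $\Phi=\mathcal K\otimes_A-$, up to a shift.

Fix a factorization $G$. The $\mathbb Z_2$-graded complex $\operatorname{Hom}_{\mathbb C[x]}(G,\mathcal K)$ consists of free $A$-modules. Its cohomology $H$ is finite over $A[x]$ and killed by the $\partial_jV$, so it is finite over $A$. Shrink $\operatorname{Spec}A$ until $H$ is free. As $A$ has finite global dimension, the complex is then homotopy equivalent to $H$. Hence
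$$\operatorname{Hom}^*(G,\Phi E)=H\otimes_AE$$
is an exact functor of the module $E$.

It follows that $\Phi$ takes each element of $\operatorname{Ext}^1(\mathcal O_p,\mathcal O_p)$ to a $G$-ghost, for any closed point $p\in\operatorname{Spec}A$. The product of a basis of this $r$-dimensional space is non-zero. Its image is non-zero in $\mathrm{hmf}^{\rm gr}(V)$. It is also non-zero in $\mathrm{hmf}(V)$, because graded morphism spaces are summands of ungraded ones. Apply Lemma 1.2(2). ∎

*Proof of Theorem 3.1.* For the upper bound, put $r=\lfloor c_W\rfloor$ and choose $a\ge3$ with $(r+1)(1-2/a)>c_W$. Then $c_W<c_F$ for the potential $F$ of Lemma 3.5, and Corollary 3.4 gives $\dim\mathcal H(W)\le r$.

For the lower bound, put $r=\lceil c_W\rceil-1$. We may assume $r\ge1$. The potential $V$ of Lemma 3.6 has $c_V=r<c_W$, so $\dim\mathcal H(W)\ge r$. ∎

### 3.2 Examples

1. Theorem 3.1 applies to every invertible polynomial, since its coefficients can be rescaled to $1$. For instance, $x^5+y^5+z^5$ gives dimension $1$, and $x^7+y^7+z^7$ gives dimension $2$.

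2. The Fermat cubic in $N$ variables gives dimension $\lfloor N/3\rfloor$ when $3\nmid N$. Splitting it into simple singularities yields only the upper bound $\lceil N/2\rceil-1$.

3. Let $Y\subset\mathbb P^{N-1}_{\mathbb C}$ be a smooth hypersurface of degree $d$, with $3\le d<N$, defined over $\overline{\mathbb Q}$. Its Kuznetsov component is $\mathrm{hmf}^{\rm gr}$ of its equation [Or1]. So it has dimension $\lfloor N-2N/d\rfloor$ whenever $d\nmid2N$. This gives $1$ for cubic threefolds, and $2$ for quartic threefolds and cubic fivefolds.

## 4. Traces on projective hypersurfaces

In this section everything is defined over $\overline{\mathbb Q}$.

### 4.1 Basic definitions

Let $Y$ be a smooth projective variety of dimension $n$, let $L$ be a line bundle, and fix $1\le m\le n$. A perfect complex $E$ has an Atiyah class $\mathrm{At}:E\to E\otimes\Omega^1_Y[1]$, natural in $E$. For $\psi:E\to E\otimes L$ put
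$$\tau(E,\psi)=\operatorname{tr}(\psi\circ\mathrm{At}^m)\in H^m(Y,\Omega^m_Y\otimes L).$$
See [BF] for these traces. We use three properties.

**(T1)** For $u:E\to E'$ and $u':E'\to E\otimes L$, we have $\tau(E,u'u)=\tau(E',uu')$. This follows from naturality of $\mathrm{At}$ and cyclicity of the trace.

**(T2)** If $E$ is a bounded complex of vector bundles and $\psi$ is a chain map, then $\tau(E,\psi)=\sum_j(-1)^j\tau(E^j,\psi^j)$. To see this, choose local connections $\nabla$. The Atiyah class is represented by their Čech differences, which preserve $j$, together with $[\nabla,d_E]$, which raises $j$. Terms involving the latter have trace zero.

**(T3)** Let $f:Z\to Y$ be finite, with $Z$ integral of dimension $n-m$, and let $t\in H^0(Z,f^*L)$. Let $\tilde Z$ be a resolution of $Z$. For every $\xi\in H^{n-m}(Y,\Omega^{n-m}\otimes L^{-1})$,
$$\int_Y\tau(f_*\mathcal O_Z,t)\,\xi=\pm\,m!\int_{\tilde Z}t\,\xi .$$

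In other words, $\tau(f_*\mathcal O_Z,t)$ is $\pm m!$ times the Gysin image of $t$. Both classes lift naturally to $H^m_{f(Z)}(Y,\Omega^m\otimes L)$. This group injects into its stalk at the generic point, because $f(Z)$ has codimension $m$. There $Z\to f(Z)$ is étale, so étale locally $Z$ is a disjoint union of copies of a smooth subvariety $Z_0$. The claim thus reduces to the standard identity $\operatorname{tr}\mathrm{At}^m(\mathcal O_{Z_0})=\pm m!\,[Z_0]$ in cohomology with supports.

### 4.2 Traces span

**Theorem 4.1.** *If $L$ is very ample, then $H^m(Y,\Omega^m\otimes L)$ is spanned by the classes $\tau(E,\psi)$ with $E$ a coherent sheaf.*

These cohomology groups are known to occur in $K_0$ of the affine cone over $Y$, by Cortiñas, Haesemeyer, Walker and Weibel [CHWW]. We follow their use of cdh descent, and then extract subvarieties from the resulting $K$-classes.

Here is the precise input. Take Hochschild homology $HH$ and negative cyclic homology $HN$ relative to $\mathbb Q$. Let $K^{\inf}$ be the homotopy fibre of the Chern character from non-connective $K$-theory to $HN$.

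**Theorem 4.2** ([CHSW, Thm. 4.6]). *On schemes of finite type over a field of characteristic zero, $K^{\inf}$ takes abstract blow-up squares to homotopy cartesian squares.*

The theories $HH$ and $HN$ can be computed from the sheafified Hochschild mixed complex [Ke]. The formula
$$\varepsilon(b_0\otimes\dots\otimes b_j)=\tfrac1{j!}\,b_0\,db_1\cdots db_j$$
defines a natural map from that complex to $\bigoplus_j\Omega^j[j]$. It turns Connes' operator $B$ into the exterior derivative, and it is a quasi-isomorphism on smooth schemes [Lo]. Differentials over $\mathbb Q$ and over $\overline{\mathbb Q}$ coincide. This is the one place where algebraicity of the coefficients is used.

*Proof of Theorem 4.1.* Fix $\alpha\in H^m(Y,\Omega^m\otimes L)$.

*Step 1: a class on the cone.* Let $C$ be the projective cone over the embedding of $Y$ by $L$, with vertex $v$. Then $T=C\setminus\{v\}$ is the total space of $L$. Let $t$ be the tautological section of the pullback of $L$ to $T$, and let $Y_0$ be its zero locus.

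The blow-up $P$ of $C$ at $v$ is a $\mathbb P^1$-bundle over $Y$, and its exceptional divisor $Y_\infty$ is a section. The section $t^{-1}$ is regular on $P\setminus Y_0$, so we have $t^{-1}\alpha\in H^m(P\setminus Y_0,\Omega^m)$. Let
$$\eta=\partial(t^{-1}\alpha)\in H^{m+1}_{Y_0}(P,\Omega^m)=H^{m+1}_{Y_0}(T,\Omega^m)$$
be its boundary. By construction, $\eta$ maps to zero in $H^{m+1}(P,\Omega^m)$.

*Step 2: lifting to $K$-theory.* As $T$ is smooth, $\varepsilon$ identifies $\eta$ with a class in $HH_{-1}$ of $T$ with supports in $Y_0$. Let $\zeta\in HH_{-1}(C)$ be its image. The pullbacks of $\zeta$ to $P$ and to $v$ vanish.

Connes' operator factors naturally as $HH_{-1}\to HN_0\to HH_0$. Let $\beta\in HN_0(C)$ be the image of $\zeta$. Its pullbacks to $P$ and to $v$ vanish too.

Theorem 4.2 gives an exact sequence
$$K_0^{\inf}(P)\oplus K_0^{\inf}(v)\to K_0^{\inf}(Y_\infty)\to K_{-1}^{\inf}(C)\to K^{\inf}_{-1}(P)\oplus K_{-1}^{\inf}(v).$$
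The first map is onto, because $Y_\infty$ is a retract of $P$. So the last map is injective, and $\beta$ maps to zero in $K_{-1}^{\inf}(C)$. Therefore $\beta$ is the Chern character of some $\gamma\in K_0(C)$.

Consider the natural additive map
$$\chi:K_0\to HN_0\to HH_0\xrightarrow{\ \varepsilon\ }H^{m+1}(-,\Omega^{m+1}).$$
Since $\varepsilon B=d\,\varepsilon$, the class $\chi(\gamma)$ is the image of $d\eta$ in $H^{m+1}(C,\Omega_C^{m+1})$.

*Step 3: cycles avoiding the vertex.* As $C$ is projective, $\gamma$ is a combination of vector bundles. Each becomes globally generated after a twist. So each is the pullback of a bundle along a morphism $\phi:C\to H$, where $H$ is the product of a Grassmannian and a projective space.

The space $H^{m+1}(H,\Omega^{m+1})$ is spanned by classes of Schubert varieties $\Sigma$. By Kleiman's theorem [Kl], a general translate of $\Sigma$ misses $\phi(v)$. Moreover, its preimage in $T$ is empty or of pure codimension $m+1$, and $\phi$ is transverse to it at the generic points of that preimage. By naturality of $\chi$, we obtain
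$$d\eta=\sum_j\lambda_j[Z_j],\qquad\lambda_j\in\overline{\mathbb Q},\tag{4.1}$$
in $H^{m+1}(C,\Omega_C^{m+1})$. Here the $Z_j\subset T$ are integral projective varieties of dimension $n-m$.

Choose an affine neighbourhood of $v$ that misses $Y_0$ and all the $Z_j$. Let $Z\subset T$ be its complement in $C$. Since $m\ge1$, we have $H^m(C\setminus Z,\Omega_C^{m+1})=0$. Hence (4.1) already holds in $H^{m+1}_Z(T,\Omega^{m+1})$.

*Step 4: taking residues.* Let $\xi\in H^{n-m}(Y,\Omega^{n-m}\otimes L^{-1})$. Then $t\xi$ is a class in $H^{n-m}(T,\Omega^{n-m})$. Multiply (4.1) by it and apply the trace
$$H^{n+1}_Z(T,\Omega^{n+1})\to H^{n+1}(P,\Omega^{n+1})=\overline{\mathbb Q}.$$

To evaluate the left side, use Čech representatives and trivialize $L$ locally. There are no non-zero $(n+1)$-forms on $Y$, so
$$d(t^{-1}\alpha)\wedge t\xi=-\frac{dt}{t}\wedge\alpha\wedge\xi .$$
Its residue along $Y_0$ is $-\alpha\wedge\xi$. Consequently
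$$\pm\int_Y\alpha\,\xi=\sum_j\lambda_j\int_{\tilde Z_j}t\,\xi .$$

Each projection $f_j:Z_j\to Y$ is proper and affine, hence finite. Since $\xi$ was arbitrary, (T3) and Serre duality show that $\alpha$ is a linear combination of the $\tau(f_{j*}\mathcal O_{Z_j},t)$. ∎

### 4.3 Proof of Proposition 3.3

#### Variables of degree one

Suppose first that all variables $z_1,\dots,z_N$ have degree one. Put
$$R=\overline{\mathbb Q}[z]/(U),\qquad Y=\operatorname{Proj}R,\qquad n=N-2=2m,\qquad s=\tfrac12d\,c_U=(m+1)d-N.$$
The next lemma is a twisted form of Griffiths' residue calculation [Gr].

**Lemma 4.3.** *There is an $R$-linear injection*
$$\iota:\bigoplus_{j>0}\operatorname{Jac}(U)_{s+j}\longrightarrow\bigoplus_{j>0}H^m(Y,\Omega^m_Y(j))$$
*that preserves $j$.*

*Proof.* Let $Y^\circ=\operatorname{Spec}R\setminus\{0\}$. It is smooth of dimension $n+1$. Since $R$ is Cohen–Macaulay, $H^0(Y^\circ,\mathcal O)=R$ and $H^b(Y^\circ,\mathcal O)=0$ for $0<b<n$. Consider the exact sequences
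$$0\to\Omega^{q-1}_{Y^\circ}\xrightarrow{\ dU\wedge\ }\Omega^q_{\mathbb A^N}|_{Y^\circ}\to\Omega^q_{Y^\circ}\to0,$$
whose middle terms are free.

For $q=n+1$, the last term is freely generated by $dz/dU$. The image of the global sections of the middle term is the Jacobian ideal. The connecting maps therefore give $R$-linear injections
$$\operatorname{Jac}(U)\hookrightarrow H^1(Y^\circ,\Omega^n)\hookrightarrow\dots\hookrightarrow H^m(Y^\circ,\Omega^{m+1}).$$
The form $dz/dU$ has degree $N-d$, and each connecting map lowers the degree by $d$. So $\operatorname{Jac}(U)_{s+j}$ lands in degree $j$.

Contraction with the Euler field is $R$-linear and gives an exact sequence
$$H^m(Y,\Omega_Y^{m+1}(j))\to H^m(Y^\circ,\Omega^{m+1})_j\to H^m(Y,\Omega^m_Y(j)).$$
For $j>0$ the first group vanishes by the Kodaira–Akizuki–Nakano theorem, since $2m+1>n$. ∎

Put $i=s-\deg h>0$. By Gorenstein duality there is $g\in\operatorname{Jac}(U)_{s+i}$ with $hg\ne0$. Then $h\,\iota(g)=\iota(hg)\neq0$. Theorem 4.1, applied with $L=\mathcal O(i)$, gives a coherent sheaf $E$ and a map $\psi:E\to E(i)$ with
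$$h\cdot\tau(E,\psi)\ne0\quad\text{in }H^m(Y,\Omega^m(s)).\tag{4.2}$$

The graded $R$-module $M=\bigoplus_{j\ge0}H^0(Y,E(j))$ is finitely generated and has associated sheaf $E$. The map $\psi$ induces a map $M\to M(i)$. We claim that the stabilization of $M$ is the required $K$.

Suppose that $h$ acts null-homotopically on it. By (F1), multiplication by $h$ then factors in $D^b(\operatorname{gr}R)$ as
$$M\xrightarrow{\ u\ }Q\xrightarrow{\ u'\ }M(\deg h),$$
where $Q$ is a bounded complex of finite graded free modules. The composite $u\psi u':Q\to Q(s)$ is represented by a chain map. Passing to sheaves and using (T1) gives
$$h\cdot\tau(E,\psi)=\tau(E,\psi u'u)=\tau(\tilde Q,u\psi u').$$

The terms of $\tilde Q$ are sums of line bundles $\mathcal O(e)$. By (T2), the right side is therefore a polynomial of degree $s$ times $c_1(\mathcal O(1))^m$. This class is the restriction of a class in $H^m(\mathbb P^{N-1},\Omega^m(s))$. That group is zero by Bott's formula, because $s>0$ and $0<m<N-1$. This contradicts (4.2).

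#### Arbitrary degrees

Now let $S=\overline{\mathbb Q}[z]$ with $\deg z_i=a_i$. Let $\tilde S=\overline{\mathbb Q}[w_1,\dots,w_N]$ with all variables of degree one. Choose general forms $f_i\in\tilde S$ of degree $a_i$. They have no common zero apart from the origin, so $z_i\mapsto f_i$ makes $\tilde S$ a finite free $S$-module.

The polynomial $\tilde U=U(f)$ is again a potential. Indeed, the evaluation map $(w,f)\mapsto f(w)$ is smooth where $w\ne0$. So the preimage of the smooth variety $\{U=0\}\setminus\{0\}$ is smooth. By generic smoothness, so is its fibre over a general $f$, which is $\{\tilde U=0\}\setminus\{0\}$.

Put $J=\det(\partial f_i/\partial w_j)$ and $\tilde h=h(f)\,J$. Then
$$\deg\tilde h=\deg h+\sum a_i-N<\tfrac12Nd-N=\tfrac12d\,c_{\tilde U}.$$

Moreover $\tilde h\ne0$ in $\operatorname{Jac}(\tilde U)$. Otherwise $f^*(h\,dz)=d\tilde U\wedge\omega$ for some polynomial form $\omega$. The trace on differential forms would give $(\deg f)\,h\,dz=dU\wedge\operatorname{Tr}\omega$, contrary to $h\neq0$ in $\operatorname{Jac}(U)$.

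By the case already proved, $\tilde h$ acts non-trivially on some graded factorization $\tilde K$ of $\tilde U$. Let $K$ be $\tilde K$ with scalars restricted to $S$. This is a graded factorization of $U$ of finite rank.

Write $f_i(w)-f_i(w')=\sum_jf_{ij}\,(w_j-w_j')$ and put $\Delta=\det(f_{ij})\in\tilde S\otimes_S\tilde S$. By Cramer's rule, $\Delta$ is killed by every $w_j-w'_j$. Its image under multiplication is $J$. Thus $e\mapsto\Delta\cdot(1\otimes e)$ is a morphism of factorizations $\tilde K\to\tilde S\otimes_SK$. Its composite with the multiplication map back to $\tilde K$ is $J\cdot\mathrm{id}$.

If $h$ were null-homotopic on $K$, it would be so on $\tilde S\otimes_SK$. Then $\tilde h=hJ$ would be null-homotopic on $\tilde K$, a contradiction. This proves Proposition 3.3, and with it Theorems 3.1 and 3.2. ∎

## Outlook

For integral $c_W$ we expect the dimension to be $c_W$. Our comparison needs the strict inequality $c_V<c_W$, which makes the twist $\mathcal O(i)$ in Section 4.3 ample. At equality the twist is trivial, and one would need ordinary algebraic cycles in place of Theorem 4.1.

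For transcendental coefficients, Step 2 of Theorem 4.1 only reaches classes that lift to absolute differential forms. Whether Theorem 3.1 persists in that case remains open. So does the question of a formula for singularities that are not quasi-homogeneous.
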